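\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath}
\newtheorem{df}{Definition}[section]
\newtheorem{theo}[df]{Theorem}
\newtheorem{cor}[df]{Corollary}
\newtheorem{pr}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\newtheorem{rem}[df]{Remark}
\newcommand{\qed}{\quad$\square$\par}
\newcommand{\e}{\varepsilon}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cU}{{\cal U}}
\numberwithin{equation}{section}

\begin{document}
\title{{\bf Rotating singularities for curvature flow\\ with triple junctions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
We study the disappearance of a grain from a planar network which moves by curvature and in which every arc has its own surface energy and its own mobility. We show that for almost all values of these constants there is no homothetically shrinking grain with three or more sides. For an open set of surface energies, containing the case of equal energies, and for mobilities close to one another, we determine what happens instead. A three-sided grain converges to a solution which shrinks and rotates at the same time, and this solution is nonlinearly stable. Its angular velocity is generically different from zero. Consequently, for an open set of initial networks in any smooth bounded domain, the grain turns infinitely often before it vanishes, no tangent flow is homothetic, the tangent flow is not unique, and the network at the singular time consists of three infinite spirals.

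\section{Introduction}

Networks moving by curvature have served as a model for grain boundaries since the work of Mullins \cite{Mu}. Their dynamics near an equilibrium is well understood. Bronsard and Reitich \cite{BR} proved local existence. Ikota and Yanagida \cite{IY} found a criterion for the linear stability of a stationary triple junction, and Garcke, Kohsaka and \v{S}ev\v{c}ovi\v{c} \cite{GKS} showed that it implies nonlinear stability. In this model each arc has its own physical constants.

Far from equilibrium the decisive event is the disappearance of a grain. The general theory of such singularities \cite{MNT,MNPS,MNP} rests on Huisken's monotonicity formula \cite{Hu}, which forces tangent flows to shrink homothetically. That formula requires the ratio of speed to curvature to be the same on all arcs. We show that the conclusion fails without this assumption, and we describe the singularity which appears in its place.

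Let $\Omega\subset\mR^2$ be a smooth bounded domain. We consider embedded networks $\Gamma_t$ made of a grain with $k\ge3$ {\it sides} $\Gamma^1_t,\dots,\Gamma^k_t$ and of $k$ {\it legs} $\Gamma^{k+1}_t,\dots,\Gamma^{2k}_t$. The legs lie outside the grain and join its vertices $p_1,\dots,p_k$ to $\partial\Omega$. The sides are oriented anticlockwise, with $\Gamma^j_t$ running from $p_j$ to $p_{j+1}$, and the leg $\Gamma^{k+j}_t$ starts at $p_j$. Indices of sides and vertices are taken modulo $k$. The equations are those of \cite{GKS}:
\begin{align}
&\beta^iV^i=\gamma^i\kappa^i &&\mbox{on }\Gamma^i_t,\label{flow}\\
&\gamma^jT^j-\gamma^{j-1}T^{j-1}+\gamma^{k+j}T^{k+j}=0 &&\mbox{at }p_j,\label{young}\\
&\Gamma^{k+j}_t\perp\partial\Omega &&\mbox{at }\Gamma^{k+j}_t\cap\partial\Omega.\label{outer}
\end{align}
Here $T^i$, $V^i$, $\kappa^i$ denote the unit tangent, the normal velocity and the curvature. The constants $\beta^i,\gamma^i$ are positive, and the three surface energies $\gamma^i$ at each junction satisfy the strict triangle inequalities. We call $m^i=\gamma^i/\beta^i$ the {\it mobility} of the $i$-th arc.

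Our first result has no smallness assumption. For generic surface energies and almost all mobilities, there is no homothetically shrinking grain with $k\ge3$ sides and $k$ unbounded legs (Theorem~\ref{th:none}).

Our main result concerns $k=3$ and mobilities close to a common value, which we take to be $1$ (Theorems~\ref{th:main} and~\ref{th:omega}). We construct a network $\Sigma_m$ and a number $\omega$ such that, for an open set of initial data, the grain vanishes at a point $x_0$ at a time $t_*$, and near $x_0$
\[
\Gamma_t\approx x_0+\sqrt{t_*-t}\;R_{\Theta(t)}\Sigma_m,\qquad
\Theta(t)=(\omega+o(1))\log\frac1{t_*-t}.
\]
Here $R_\vartheta$ is the rotation by the angle $\vartheta$. We compute $\omega$ to first order in the mobilities and prove that it is generically nonzero. The phenomenon needs differences both in the surface energies and in the mobilities, but arbitrarily small differences suffice.

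For equal mobilities, homothetic grains were studied in \cite{CG,BHM}, the instability of several of them in \cite{Ch}, and convergence to the homothetic lens in \cite{Sch}. Uniqueness of the tangent flow is among the questions raised in \cite{MNPS}. It was proved for nondegenerate compact blow-ups in \cite{PP}, and it has recently been announced for embedded surfaces in $\mR^3$ at the first singular time \cite{OA}. Single curves which rotate while they shrink were classified by Halldorsson \cite{Ha}, but the monotonicity formula prevents them from being tangent flows of the curve shortening flow. To our knowledge, no singularity with a nonunique tangent flow was previously known for (\ref{flow})--(\ref{outer}). We use the first integral of Abresch and Langer \cite{AL}, the eigenfunctions generated by symmetries as in \cite{CM}, and the idea of describing a blow-up by a Liouville theorem for ancient solutions, as in \cite{MZ}.

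The plan is the following. Section~\ref{sec:par} contains the equations for the tangent angle and the curvature. In Section~\ref{sec:hom} we prove the nonexistence theorem and construct a homothetic three-sided grain for equal mobilities. Its spectrum is analyzed in Section~\ref{sec:lin}. In Section~\ref{sec:uni} we show that at most one ancient solution stays close to it when the mobilities are perturbed. Section~\ref{sec:est} provides a priori estimates up to the vanishing time, and the main theorems are proved in Section~\ref{sec:stab}.

\section{Parameterization and governing equations}\label{sec:par}

We parameterize each arc by the arc length $s$ from its initial point. We write $T=(\cos\theta,\sin\theta)$, $R=R_{\pi/2}$, $N=RT$ and $\kappa=\theta_s$, and we drop the index of the arc when possible. By (\ref{young}) there are constants $a_j,b_j\in(-\pi/2,\pi/2)$ with $a_j+b_j>0$, depending only on the surface energies, such that at $p_j$
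\begin{equation}\label{angles}
\theta^j=\theta^{k+j}+\frac\pi2+a_j,\qquad
\theta^{j-1}=\theta^{k+j}+\frac\pi2-b_j\pmod{2\pi}.
\end{equation}
They satisfy
\begin{equation}\label{sines}
\gamma^j\cos a_j=\gamma^{j-1}\cos b_j,\qquad
\gamma^{k+j}=\gamma^j\sin a_j+\gamma^{j-1}\sin b_j .
\end{equation}
For equal surface energies $a_j=b_j=\pi/6$.

Let $X(s,t)$ be the parameterization of an arc starting at the junction $p$, and write $X_t=VN+vT$ with $V=m\kappa$. The computations of \cite[Section 5]{GKS} give
\begin{gather}
\theta_t=m\theta_{ss}+v\theta_s,\qquad
\kappa_t=m\kappa_{ss}+v\kappa_s+m\kappa^3,\label{evol}\\
v(s)=\dot p\cdot T(0)+m\int_0^s\kappa^2\,ds .\label{tang}
\end{gather}
The length $\ell$ of the side $\Gamma^j$ satisfies $\dot\ell=\dot p_{j+1}\cdot T(\ell)-v(\ell)$, and the length of a leg satisfies $\dot\ell=-v(\ell)$. At the outer end of a leg,
\begin{equation}\label{robin}
\kappa_s+h\kappa=0,
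\end{equation}
where $h$ is the signed curvature of $\partial\Omega$.

We write $\sum\pm$ for a sum over the three arcs at a junction, with the signs of (\ref{young}). Since $V=\dot p\cdot N$ on all three arcs,
\begin{equation}\label{kirch}
\sum\pm\gamma m\,\theta_s=0,
\end{equation}
and each tangential velocity $\dot p\cdot T$ is a fixed linear combination of the three normal velocities.

We call a network of class $C^3$ {\it compatible} if it satisfies (\ref{young}), (\ref{outer}) and (\ref{kirch}). A compatible network generates a classical solution for a short time, which is smooth for $t>0$. The proof in \cite{BR} checks the boundary conditions at one end point at a time, so it applies to our networks.

By $\Gamma[S]$ we denote the sides together with the parts $0\le s\le S$ of the legs. Functions on a side are regarded as functions of $\sigma=s/\ell\in[0,1]$ when different times or different solutions are compared.

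\begin{lem}\label{lem:reg}
Consider a solution on $[0,t_1)$. Suppose that the mobilities and the lengths of the sides lie in $[1/C_0,C_0]$, that the legs are longer than $S+1$, and that $|\kappa|\le C_0$ on $\Gamma_t[S+1]$.
\begin{itemize}
\item[(i)] For $t\ge t_0>0$, every derivative of $\kappa$ is bounded on $\Gamma_t[S]$ in terms of $C_0$, $S$, $t_0$ and the surface energies.
\item[(ii)] If the initial network is compatible and $|\kappa_s|\le C_0$ on $\Gamma_0[S+1]$, then the parabolic H\"older norm $C^{1/2,1/4}$ of $\kappa$ on $\Gamma_t[S]$ is bounded in the same way up to $t=0$.
\item[(iii)] If $t_1<\infty$, the curvature is bounded on the whole network, and all lengths stay between two positive constants, then the solution extends beyond $t_1$.
\end{itemize}
\end{lem}
{\it Proof.}
On a side, the first equation in (\ref{evol}) has the form $\theta_t-m\ell^{-2}\theta_{\sigma\sigma}=F$. On a leg it has the form $\theta_t-m\theta_{ss}=F$. In both cases $F$ is bounded, and the lengths are Lipschitz in time. Testing the equation with a fixed cut-off function shows that $\theta$ changes by a bounded amount on time intervals of length one.

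The boundary conditions (\ref{angles}) and (\ref{kirch}) are linear in $\theta$, with coefficients which are Lipschitz in time. They satisfy the complementing condition. Indeed, for decaying exponential solutions on three half-lines, the homogeneous form of (\ref{angles}) makes the three amplitudes equal, and (\ref{kirch}) forces this amplitude to vanish because $\sum\gamma\sqrt m>0$.

The local $W^{2,1}_p$ estimates of Solonnikov \cite{So} with $p>6$ now give a $C^{1/2,1/4}$ bound for $\kappa$. Under the assumptions of (ii) they hold up to $t=0$. It follows that $F$ and $\dot\ell$ are H\"older continuous, and repeated use of the Schauder estimates of \cite{So} gives (i).

For (iii) we also map the legs onto fixed intervals. At an outer end, (\ref{outer}) prescribes $\theta$ as a smooth function of the end point, which moves with speed $|V|$. This is a Dirichlet condition with Lipschitz data, so the same argument bounds all derivatives there. We can then restart the flow at $t_1$. \qed

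\section{Homothetically shrinking grains}\label{sec:hom}

On a network in $\mR^2$ we put
\[
r=|x|,\qquad G=x\cdot T,\qquad H=-x\cdot N .
\]
Then $rr_s=G$, $H_s=\kappa G$ and $G_s=1-\kappa H$. The family $\sqrt{-t}\,R_{-\omega\log(-t)}\Sigma$, $t<0$, solves (\ref{flow}) if and only if
\begin{equation}\label{soliton}
m\kappa=\tfrac12H+\omega G\qquad\mbox{on }\Sigma .
\end{equation}
In this case
\begin{equation}\label{first}
\bigl(He^{-r^2/4m}\bigr)_s=\frac\omega m\,G^2e^{-r^2/4m}.
\end{equation}
Moreover (\ref{young}) gives
\begin{equation}\label{torque}
\sum\pm\gamma H=0\qquad\mbox{at each junction.}
\end{equation}
A {\it homothetic grain} is an embedded network with $k$ sides and $k$ unbounded legs which satisfies (\ref{young}) and (\ref{soliton}) with $\omega=0$.

Let $\omega=0$ and $m=1$, and consider an arc with $H>0$. Write $H=r\cos\psi$ and $G=r\sin\psi$ with $|\psi|<\pi/2$, and let $\varphi$ be the polar angle. Then
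\begin{equation}\label{ode}
r_s=\sin\psi,\qquad\psi_s=\Bigl(\frac1r-\frac r2\Bigr)\cos\psi,\qquad\varphi_s=\frac{\cos\psi}r .
\end{equation}
With $g(r)=re^{-r^2/4}$, the quantity $q=g(r)\cos\psi$ is constant. The function $g$ increases on $(0,\sqrt2)$ and decreases afterwards. For $q<g(\sqrt2)$ the radius oscillates between the two roots of $g(r)=q$. The polar angle $P(q)$ swept out during one period tends to $\pi$ as $q\to0$; see \cite{AL}.

We call the surface energies {\it generic} if
\begin{equation}\label{generic}
a_j\ne0,\qquad b_j\ne0,\qquad\cos a_j\ne\cos b_{j+1}\qquad\mbox{for all }j .
\end{equation}
The angles $a_j,b_j$ are nonconstant analytic functions of $\gamma^{k+j}$, whereas $b_{j+1}$ does not depend on $\gamma^{k+j}$. Hence (\ref{generic}) holds on an open set of full measure.

\begin{theo}\label{th:none}
Let $k\ge3$ and let the surface energies be generic. Then for almost every $(m^1,\dots,m^k)$, and for all mobilities of the legs, there is no homothetic grain.
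\end{theo}
{\it Proof.}
Consider a homothetic grain. By (\ref{first}) and $|H|\le r$, an arc on which $H\ne0$ is bounded. So $H=0$ on the legs, and they lie on lines through the origin.

By (\ref{first}) and (\ref{torque}), either $H$ has one strict sign on all sides or it vanishes on all sides. In the second case all sides are radial segments. As adjacent sides are not parallel, all vertices would lie at the origin, which is impossible. Thus the polar angle is strictly monotone along the boundary of the grain. It follows that $H>0$, that the sides sweep out the total angle $2\pi$, and that the legs point away from the origin. By (\ref{angles}), the side $\Gamma^j$ starts with $\psi=-a_j$ and ends with $\psi=b_{j+1}$.

Put $r_j=|p_j|$, $x_j=\log(r_{j+1}/r_j)$ and $d_j=\log(\cos b_{j+1}/\cos a_j)\ne0$. After division by $\sqrt{m^j}$, the side $\Gamma^j$ solves (\ref{ode}). Let $\rho^-_j$ and $\rho^+_j$ be the radii of its end points after this scaling. Conservation of $q$ gives $x_j\ne0$ and
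\begin{equation}\label{radii}
(\rho_j^-)^2=\frac{4(x_j+d_j)}{e^{2x_j}-1},\qquad\rho^+_j=e^{x_j}\rho^-_j .
\end{equation}
So $x_j$ lies in one of the two open half-lines on which $x(x+d_j)>0$. On each half-line, (\ref{radii}) determines $\rho^\pm_j$ and $q$ as analytic functions of $x_j$. The limits of the radii are as follows:
\[
\begin{array}{c|cccc}
x_j\to&0&-d_j&+\infty&-\infty\\ \hline
\rho^-_j\to&\infty&0&0&\infty\\
\rho^+_j\to&\infty&0&\infty&0
\end{array}
\]
In every case $q\to0$. At the two ends of either half-line, exactly one of the two radii has different limits.

Let $\phi(\rho,q)\in(0,P(q)/2)$ be the polar angle between a point of minimal radius and the next point of radius $\rho$. The angle swept out by $\Gamma^j$ equals
\[
\Phi_j(x_j)={\rm sgn}(b_{j+1})\,\phi(\rho_j^+,q)+{\rm sgn}(a_j)\,\phi(\rho^-_j,q)+n_jP(q)
\]
for some integer $n_j$. Fix $n_j$ and the half-line. Since $a_j,b_{j+1}\ne0$, the end points are not extrema of the radius, and $\Phi_j$ is analytic on the whole half-line.

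We compute its limits. If $\rho\to0$ with $\psi$ fixed, then $\phi\to|\psi|$, because $d\varphi/d\psi=(1-r^2/2)^{-1}$. If $\rho\to\infty$, then $\phi\to\pi/2$. Indeed, the previous case gives $\liminf\phi\ge\psi'$ for every $\psi'<\pi/2$, while $\phi<P/2\to\pi/2$. As $|a_j|,|b_{j+1}|<\pi/2$, the function $\Phi_j$ has finite and different limits at the two ends of the half-line. In particular it is not affine.

A homothetic grain must satisfy
\[
\sum_jx_j=0,\qquad\sum_j\Phi_j(x_j)=2\pi .
\]
The first equation defines a convex open subset of a hyperplane in the product of the half-lines. On it we use $x_1,\dots,x_{k-1}$ as coordinates. If the second equation held identically, then differentiation with respect to $x_1$ and $x_2$ would give $\Phi_k''=0$ on an interval, which we have excluded. By analyticity, the solutions form a null set of the hyperplane.

Finally $m^j=r_j^2/\rho^-_j(x_j)^2$ is a smooth function of $(r_1,x_1,\dots,x_{k-1})$. So the mobilities lie in a null set of $\mR^k$. There are only countably many choices of the half-lines and of the $n_j$, and the theorem follows. \qed

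\begin{cor}
For the coefficients of Theorem~\ref{th:none}, there is no solution for which $(t_*-t)^{-1/2}(\Gamma_t-x_0)$ converges in $C^1_{\rm loc}$, as $t\to t_*$, to an embedded network with $k$ sides and $k$ unbounded legs.
\end{cor}
{\it Proof.}
The limit satisfies (\ref{young}). Writing its arcs locally as graphs, we see that they are stationary weak solutions of the rescaled equation. Hence they are smooth and solve (\ref{soliton}) with $\omega=0$. \qed

\medskip
From now on $k=3$. We call the surface energies {\it admissible} if all $a_j,b_j$ are positive and if, for $m^1=\dots=m^6=1$, there is a homothetic grain $\Sigma_*$ whose sides lie in the open disc $\{r<\sqrt2\}$. Its vertices are denoted by $p_j^*$.

\begin{lem}\label{lem:star}
The admissible surface energies form an open set which contains the case of equal surface energies.
\end{lem}
{\it Proof.}
Let $a_j,b_j>0$ and $0<z<z_{\max}=g(\sqrt2)\min_j\gamma^j\cos a_j$. On the $j$-th side define $r\in(0,\sqrt2)$ by
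\[
\gamma^jg(r)\cos\psi=z,\qquad-a_j\le\psi\le b_{j+1}.
\]
These are trajectories of (\ref{ode}). By (\ref{sines}) their radii match at the vertices. By (\ref{first}) and (\ref{torque}), every homothetic grain with sides in $\{r<\sqrt2\}$ is of this form. With radial legs attached, the trajectories form a homothetic grain exactly when
\[
\Phi(z)=\sum_j\int_{-a_j}^{b_{j+1}}\frac{d\psi}{1-r^2/2}=2\pi .
\]
The function $\Phi$ is continuous and strictly increasing, and $\Phi(0+)=\sum(a_j+b_j)$. So admissibility means that $\sum(a_j+b_j)<2\pi<\Phi(z)$ for some $z<z_{\max}$. This is an open condition.

For equal surface energies $\Phi(0+)=\pi$. At $z=z_{\max}$ the function $u=1-r^2/2$ satisfies
\[
\frac3{4\cos^2\psi}=(1-u)e^u\le1-\frac{u^2}2 .
\]
Thus $u^2\le(1-4\sin^2\psi)/(2\cos^2\psi)$, and by monotone convergence
\[
\Phi(z_{\max}-)\ge6\sqrt2\int_0^{\pi/6}\frac{\cos\psi\,d\psi}{\sqrt{1-4\sin^2\psi}}=\frac{3\pi}{\sqrt2}>2\pi .\quad\square
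\]

\begin{rem}
Theorem~\ref{th:none} needs a condition on the surface energies. If they are all equal, we can take symmetric sides with all vertices at the same radius. For all mobilities close to $1$, the inequalities in the last proof allow us to choose this radius so that the total angle is $2\pi$.
\end{rem}

For the rest of the paper we fix admissible surface energies. Constants may depend on them.

\section{Linearization}\label{sec:lin}

In this section all mobilities are equal to $1$. Let $\xi$ be a vector field along $\Sigma_*$ which is continuous at the junctions, and put $f=\xi\cdot N$. To first order, the displacement $\xi$ changes the tangent angle by $f_s+\kappa\,\xi\cdot T$, and it changes $\kappa-H/2$ by
\[
Lf=f_{ss}-\tfrac12Gf_s+(\kappa^2+\tfrac12)f .
\]
The linearized junction conditions are
\begin{equation}\label{linbc}
\sum\pm\gamma f=0,\qquad
f_s+\kappa\,\xi\cdot T\ \mbox{ is the same on the three arcs.}
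\end{equation}
Three values of $f$ satisfying the first condition determine the vector $\xi$ at the junction.

Put $w=e^{-r^2/4}$, and let $L^2_w$ carry the inner product $\sum_i\gamma^i\int f\tilde f\,w\,ds$. Integration by parts shows that $-L$ with the conditions (\ref{linbc}) belongs to the form
\begin{align*}
I[f,\tilde f]={}&\sum_i\gamma^i\int_{\Sigma^i_*}\bigl\{f_s\tilde f_s-(\kappa^2+\tfrac12)f\tilde f\bigr\}w\,ds\\
&-\sum_{j}\Bigl(\sum\pm\gamma\kappa w\,(\xi\cdot T)\tilde f\Bigr)(p^*_j).
\end{align*}
Its domain consists of the weighted $H^1$ functions which satisfy the first condition in (\ref{linbc}). The form is symmetric, because $(\xi\cdot T)(\tilde\xi\cdot N)-(\tilde\xi\cdot T)(\xi\cdot N)$ does not depend on the arc and $\sum\pm\gamma\kappa=0$. Its domain is compactly embedded in $L^2_w$. So $L$ is self-adjoint with discrete spectrum.

\begin{pr}\label{pr:gap}
The eigenfunctions of $L$ with nonnegative eigenvalues span the four-dimensional space
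\[
Z=\{(\alpha x+\alpha'Rx+e)\cdot N\mid\alpha,\alpha'\in\mR,\ e\in\mR^2\}.
\]
\end{pr}
{\it Proof.}
The fields $x$, $e$ and $Rx$ preserve angles, so their normal components satisfy (\ref{linbc}). Direct computation gives the eigenvalues $1$, $1/2$ and $0$, respectively. A field $\alpha x+\alpha'Rx+e$ which is tangent to all arcs vanishes at the three vertices and hence identically. So $\dim Z=4$. By the min-max principle it suffices to show that $I$ is positive on a subspace of codimension at most four.

On the sides, $\gamma\kappa w$ equals one constant $K>0$, by (\ref{first}) and (\ref{torque}). There we use $\theta$ as the variable and denote its derivative by a prime. Since $\kappa=H/2$, we have $H'=G$ and $G'=2/H-H$. The integral over a side becomes
\[
K\int\bigl\{f'^2-(1+2/H^2)f^2\bigr\}d\theta .
\]
The function $G$ solves $G''+(1+2/H^2)G=0$. The function $u=2-r^2$ is positive and satisfies $u''=-4u/H^2$, so that
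\[
u''+(1+2/H^2)u=(1-2/H^2)u<0 .
\]
Hence this integral is positive for nonzero functions vanishing at both ends of the side.

Consider the functions $f$ which, at both ends of the $j$-th side, agree with $\mu_jG$ for some number $\mu_j$, and for which $\mu_1+\mu_2+\mu_3=0$. As $G\ne0$ at the ends, these are four linear conditions. For such $f$ the $j$-th side contributes at least $K\mu_j^2[GG']$, where the bracket denotes the difference of the end values. On a leg, the substitution $f=r\hat f$ gives
\[
\int_{r_j}^\infty(f_r^2-\tfrac12f^2)w\,dr=\int_{r_j}^\infty r^2\hat f_r^2\,w\,dr-\frac{f^2w}{r}\Big|_{r=r_j}.
\]

We now collect the terms belonging to the vertex $p_j^*$. We write $r,a,b,\mu,\nu$ for $r_j,a_j,b_j,\mu_j,\mu_{j-1}$, and we put $A=\tan a$, $B=\tan b$. In the frame $(p^*_j/r,Rp^*_j/r)$, the normal of the outgoing side is $(-\cos a,-\sin a)$ and that of the incoming side is $(-\cos b,\sin b)$. The corresponding values of $f$ are $-\mu r\sin a$ and $\nu r\sin b$. Therefore
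\[
\xi_1=\frac{rAB(\mu-\nu)}{A+B},\qquad\xi_2=\frac{r(A\mu+B\nu)}{A+B}.
\]
By (\ref{sines}), $\gamma^{3+j}w=2K(A+B)/r$ at the vertex. After division by $K$ the contributions are
\begin{align*}
\mbox{sides:}\quad&\mu^2(2A-r^2\sin a\cos a)+\nu^2(2B-r^2\sin b\cos b),\\
\mbox{leg:}\quad&-2(A+B)\,\xi_2^2/r^2,\\
\mbox{junction:}\quad&\mu^2r^2\sin a\cos a+\nu^2r^2\sin b\cos b-(\mu-\nu)\,r\xi_1 .
\end{align*}
Adding them and summing over the vertices, we obtain
\[
I[f,f]\ge K\sum_{j=1}^3(2-r_j^2)\,\frac{\tan a_j\tan b_j}{\tan a_j+\tan b_j}\,(\mu_j-\mu_{j-1})^2\ge0 .
\]
If $I[f,f]=0$, all $\mu_j$ are equal and hence zero. Then $f$ vanishes at the junctions, and the terms which we dropped show that $f=0$. \qed

\section{Uniqueness of the ancient solution}\label{sec:uni}

We remove the similarities of the plane by writing a solution as
\begin{equation}\label{normal}
X=p_1(t)+\lambda(t)R_{\Theta(t)}(y-p_1^*),\qquad d\tau=dt/\lambda^2 .
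\end{equation}
Here $\lambda$ and $\Theta$ are chosen so that the grain of the {\it normalized network} $y$ has the same perimeter as that of $\Sigma_*$, and so that the leg at $p_1^*$ has the same tangent as in $\Sigma_*$. Throughout this section, lengths and curvatures refer to $y$. They determine $y$ completely. Equation (\ref{flow}) becomes
\begin{equation}\label{nflow}
y_\tau\cdot N=m\kappa+(\alpha y-\varpi Ry+e)\cdot N,\qquad\alpha=-\lambda\dot\lambda,\quad\varpi=\Theta_\tau .
\end{equation}
By Section~\ref{sec:par}, $\alpha$ is a smooth function of the mobilities, of the lengths of the sides, of the values of $\kappa$ at the junctions, and of the integrals of $\kappa^2$ over the sides. The number $\varpi$ and the vector $e$ depend in addition on $\kappa_s$ at $p_1^*$. For $\Sigma_*$ and $m=1$ we have $\alpha=1/2$, $\varpi=0$ and $e=0$. On a leg,
\begin{equation}\label{nleg}
\kappa_\tau=m\kappa_{ss}+(v-\alpha s)\kappa_s-\alpha\kappa+m\kappa^3,
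\end{equation}
with $v$ given by (\ref{tang}) in normalized units.

For two normalized networks we put
\[
D(y,\tilde y)=\sum_{j=1}^3\Bigl\{|\ell^j-\tilde\ell^j|+\sup_\sigma|\kappa^j-\tilde\kappa^j|+|\kappa^{3+j}(0)-\tilde\kappa^{3+j}(0)|\Bigr\},
\]
and $D(y)=D(y,\Sigma_*)$. We write $|m-1|=\max_i|m^i-1|$. If $D(y)$ and $|m-1|$ are small, then
\begin{equation}\label{basic}
\tfrac14\le\alpha\le1,\qquad\tfrac12\le m^i\le2,\qquad\lambda|\dot p_j|\le C_1,
\end{equation}
where $C_1$ depends only on $\Sigma_*$. We fix $c=4(C_1+13)$.

Let $\cA(\delta,m)$ be the set of normalized solutions for $\tau\le0$, with legs of infinite length, such that for all $\tau\le0$
\[
D(y(\tau))\le\delta,\qquad|\kappa(s,\tau)|\le\frac{c\delta}{c+s}\quad\mbox{on the legs.}
\]

\begin{theo}\label{th:unique}
There is $\delta_0>0$ such that $\cA(\delta,m)$ contains at most one element whenever $\delta\le\delta_0$ and $|m-1|\le\delta_0$.
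\end{theo}
{\it Proof.}
Otherwise there are $\delta_n\to0$, $m_n\to1$ and different elements $y_n,\tilde y_n$ of $\cA(\delta_n,m_n)$. By Lemma~\ref{lem:reg}, both sequences converge to $\Sigma_*$ smoothly on each part $\Gamma[S]$, uniformly in $\tau$. Put
\[
D_n=\sup_{\tau\le0}D(y_n,\tilde y_n),\qquad
d_n=D_n+\sup_{\tau\le0}\,\sup_{\rm legs}|\kappa_n-\tilde\kappa_n|>0 .
\]

{\it Step 1. We have $d_n\le3D_n$ for large $n$.}
On the legs $v$ is bounded. Interior estimates for the second equation in (\ref{evol}), on parabolic cylinders of size comparable to $\lambda$, give $|\tilde\kappa_s|\le C\delta_n/(1+s)$ for $s\ge1$. For $s\le1$ we know that $\tilde\kappa_s\to0$ uniformly. Moreover $|\alpha-\tilde\alpha|\le Cd_n$ and $|v-\tilde v|\le Cd_n(1+s)$. By (\ref{nleg}), the difference $u=\kappa_n-\tilde\kappa_n$ solves
\[
u_\tau=mu_{ss}+(v-\alpha s)u_s-Qu+F,
\]
where $Q=\alpha-m(\kappa^2+\kappa\tilde\kappa+\tilde\kappa^2)\ge1/8$ and
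\[
F=\{v-\tilde v-(\alpha-\tilde\alpha)s\}\tilde\kappa_s-(\alpha-\tilde\alpha)\tilde\kappa,\qquad\sup|F|=o(d_n).
\]
For $\tau\ge\tau_0$ we compare $\pm u$ with the supersolution
\[
D_n+8\sup|F|+d_ne^{-(\tau-\tau_0)/8}+\epsilon(s+8\sup|v|).
\]
Letting $\epsilon\to0$ and $\tau_0\to-\infty$, we get $|u|\le D_n+o(d_n)$. This proves the claim. After a shift in time we may therefore assume that
\begin{equation}\label{nonzero}
D(y_n(0),\tilde y_n(0))\ge d_n/6 .
\end{equation}

{\it Step 2. Passage to the linearized problem.}
On a $\tau$-interval of length two, rescale both solutions as in (\ref{normal}), but keep each rotation fixed at its initial value. The two tangent angles then solve the system from the proof of Lemma~\ref{lem:reg}, with an additional drift due to the scaling. The coefficients of this system depend smoothly on the lengths, on the values of $\kappa$ at the junctions and on integrals of $\kappa^2$.

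The difference of the angles thus solves a linear system of the same type. Its right hand side and its initial value are locally $O(d_n)$, and its boundary data are $O(d_n)$ in the Lipschitz norm. The estimates used in Lemma~\ref{lem:reg} show that all derivatives of the difference are locally $O(d_n)$ on the second half of the interval. The same then holds for the differences of $\alpha$, $\varpi$ and $e$.

So a subsequence of $(y_n-\tilde y_n)/d_n$ converges locally smoothly to a vector field $\xi(\cdot,\tau)$ along $\Sigma_*$, $\tau\le0$. This field is continuous at the junctions. The definition of $d_n$ gives $|\xi_s|\le C(1+s)$ and $|\xi|\le C(1+s)^2$, uniformly in $\tau$. By (\ref{angles}) and (\ref{nflow}), the function $f=\xi\cdot N$ satisfies (\ref{linbc}) and
\[
f_\tau-Lf\in Z\qquad\mbox{for every }\tau\le0 .
\]

{\it Step 3. Conclusion.}
Let $f_0$ be an eigenfunction of $L$ orthogonal to $Z$. By Proposition~\ref{pr:gap} its eigenvalue $\mu$ is negative. The growth bounds justify testing the equation with $f_0$. We find that the inner product of $f$ and $f_0$ is bounded for $\tau\le0$ and is a multiple of $e^{\mu\tau}$. Hence it vanishes, and $f(\cdot,0)\in Z$.

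Thus $\xi(\cdot,0)$ is the sum of an infinitesimal similarity and a tangential field. The tangential field is continuous at the junctions, so it vanishes there and does not change any length. The perimeter is fixed by the normalization, so the similarity is a rigid motion. Our parameterizations have constant speed on the sides and unit speed on the legs, so the tangential field is zero. Hence $\xi(\cdot,0)$ changes neither lengths nor curvatures to first order. This contradicts (\ref{nonzero}). \qed

\section{A priori estimates and existence up to the vanishing time}\label{sec:est}

We return to the original variables and describe the initial data. Fix $p\in\Omega$ and three smooth embedded {\it reference arcs} which run in $\Omega$ from $p$ to $\partial\Omega$. They are assumed to be disjoint except for $p$, to meet $\partial\Omega$ orthogonally, and to coincide near $p$ with the rays $p+[0,\infty)p_j^*$. For small $\lambda_0>0$ replace the segments from $p$ to $p+\lambda_0p_j^*$ by the sides of $p+\lambda_0\Sigma_*$.

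Let $\cU(\lambda_0,\eta)$ be the set of compatible networks obtained from this network by a displacement $\xi$ which satisfies, for $n=0,1,2,3$,
\[
|\partial_s^n\xi|<\eta\lambda_0^{1-n}\ \mbox{ on the sides},\qquad
|\partial_s^n\xi|<\eta\lambda_0(\lambda_0+s)^{-n}\ \mbox{ on the legs.}
\]
This set is open in the $C^3$ topology among compatible networks. It is not empty if $|m-1|$ is a sufficiently small multiple of $\eta$. Indeed, (\ref{kirch}) can be achieved by changing the curvature of each leg at its junction by $O(|m-1|/\lambda_0)$, keeping the position and the tangent there fixed.

We fix $\delta\le\delta_0$ so small that (\ref{basic}) holds, that $c\delta\le1/4$, and that a further smallness condition in Lemma~\ref{lem:emb} is met. The number $\delta$ depends only on $\Sigma_*$. Whenever we require $\lambda_0$ to be small, the bound may depend on $\Omega$ and on the reference arcs.

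\begin{lem}\label{lem:legs}
There is a constant $\Lambda$, depending on $\Omega$ and on the reference arcs, with the following property. Let $\eta$, $|m-1|$ and $\lambda_0$ be small and let $\Gamma_0\in\cU(\lambda_0,\eta)$. As long as $D(y)\le\delta$, we have on the legs
\begin{equation}\label{legbound}
|\kappa|\le\frac{c\delta}{s+c\lambda}+\Lambda,\qquad|X_t|\le\frac{C_2}\lambda,
\end{equation}
where $C_2$ depends only on $\Sigma_*$. The lengths of the legs change by at most $4C_2\lambda(0)$.
\end{lem}
{\it Proof.}
By (\ref{basic}) we have $-\dot\lambda\ge1/(4\lambda)$. Therefore
\begin{equation}\label{timeint}
t\le2\lambda(0)^2,\qquad\int_{t'}^t\frac{dt}\lambda\le4\lambda(t') .
\end{equation}
We first assume that the length of each leg stays within a factor two of its initial value. Let ${\cal P}=\partial_t-m\partial_s^2-v\partial_s$, so that ${\cal P}\kappa=m\kappa^3$.

Put $K_1=c\delta/(s+c\lambda)$. By (\ref{tang}) and (\ref{basic}) we have $v\ge-C_1/\lambda$. Hence
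\[
{\cal P}K_1-4mK_1^3\ge\frac{c\delta}{\lambda(s+c\lambda)^2}\Bigl(c\alpha-C_1-\frac{12}c\Bigr)>0 .
\]
Let $h_0=\max|h|$. Choose a smooth function $\chi\ge1$ on $\mR^2$, constant outside a ball, whose outer normal derivative on $\partial\Omega$ is at least $(h_0+1)\chi$. Put $K_2=\Lambda_0e^{Bt}\chi(X)$. Since ${\cal P}\chi(X)=-mD^2\chi(T,T)$, we can choose $B$, depending on $\Lambda_0$, so that ${\cal P}K_2>4mK_2^3$ while $e^{Bt}\le2$. By (\ref{timeint}) the last condition holds if $\lambda_0$ is small. The sum $K=K_1+K_2$ then satisfies ${\cal P}K>mK^3$.

At $s=0$ we have $|\kappa|\le\delta/\lambda<K$. At $t=0$ we have $|\kappa|\le C\eta/(\lambda_0+s)+C'$, where $C'$ depends on the reference arcs. So $|\kappa|<K$ initially if $\eta$ is small and $\Lambda_0>C'$. At the outer end $K_s>h_0K$ if $\Lambda_0$ is large. In view of (\ref{robin}), the maximum principle gives $|\kappa|<K$. This is the first bound in (\ref{legbound}).

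For small $\lambda_0$ it implies $\int\kappa^2\,ds\le C/\lambda$, and the second bound follows from (\ref{tang}). The bound for the lengths follows from (\ref{timeint}). For small $\lambda_0$ it also removes our preliminary assumption. \qed

\begin{pr}\label{pr:trap}
There are $\eta,\e>0$, depending only on $\Sigma_*$, with the following property. If $|m-1|<\e$, $\lambda_0$ is small and $\Gamma_0\in\cU(\lambda_0,\eta)$, then the solution exists until a finite time $t_*$ at which $\lambda\to0$ and $\tau\to\infty$. Moreover $D(y)<\delta$ on $[0,t_*)$.
\end{pr}
{\it Proof.}
As long as $D(y)\le\delta$ and $\lambda$ stays away from zero, Lemmas~\ref{lem:legs} and~\ref{lem:reg}(iii) allow us to continue the solution. Also $(\lambda^2)^{\displaystyle\cdot}=-2\alpha\in[-2,-1/2]$. So it suffices to show that $D(y)$ cannot reach $\delta$.

If this is false, there are solutions with $\eta_n\to0$ and $m_n\to1$ for which $D(y_n)=\delta$ for the first time at some $\tau_n>0$. We can take $\lambda_{0,n}$ so small that $\Lambda_n\lambda_{0,n}\to0$ and that the normalized lengths of the straight parts of the reference arcs tend to infinity.

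Shift $\tau_n$ to zero. By Lemmas~\ref{lem:reg} and~\ref{lem:legs}, a subsequence converges, with locally uniform convergence of the curvature, to a normalized solution with $m=1$ and infinite legs. It satisfies the bounds defining $\cA(\delta,1)$, and $D(y(0))=\delta$.

If $\tau_n\to\infty$, the limit is ancient. If $\tau_n$ stays bounded, then by Lemma~\ref{lem:reg}(ii) the limit starts from $\Sigma_*$. We extend it by $\Sigma_*$ to earlier times. The tangent angle of the extension belongs locally to $W^{2,1}_p$, so the extension is smooth by the proof of Lemma~\ref{lem:reg}. In both cases we have an element of $\cA(\delta,1)$ different from $\Sigma_*$. This contradicts Theorem~\ref{th:unique}. \qed

\medskip
Arcs with different mobilities do not obey an avoidance principle, so embeddedness needs a separate argument.

\begin{lem}\label{lem:emb}
The solutions in Proposition~\ref{pr:trap} remain embedded in $\overline\Omega$ and meet $\partial\Omega$ only at the outer ends of the legs. There are $c_*,s_1>0$ such that, for $\lambda(t)\le s\le s_1$, the point of a leg with parameter $s$ has distance at least $c_*s$ from the sides, from the parts $[0,s]$ of the other legs, and from the part $[0,s/2]$ of its own leg.
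\end{lem}
{\it Proof.}
The network $\Sigma_*$ has this separation property for $s\ge1$, with a constant which we call $4c_*$. By (\ref{legbound}) and (\ref{timeint}), and by the corresponding bounds on the sides, every parameterized point moves by at most $C_3\lambda(t')$ after the time $t'$. Here $C_3$ depends only on $\Sigma_*$. Fix $M\ge1$ with $2C_3/M\le c_*$.

We require $\delta$ to be so small that, for small $\lambda_0$, the part $y[M]$ is embedded and has the separation property with the constant $2c_*$. This settles the case $s\le M\lambda(t)$.

If $M\lambda(t)<s\le M\lambda(0)$, choose $t'<t$ with $M\lambda(t')=s$. At time $t'$ the distances in question are at least $2c_*s$. Afterwards they decrease by at most $2C_3s/M\le c_*s$. If $M\lambda(0)<s\le s_1$, we argue in the same way with $t'=0$, where $s_1$ is chosen so that the reference arcs are straight up to length $2s_1$.

Decreasing $s_1$, we see from (\ref{legbound}) that the tangent turns by less than $\pi/2$ on $[s/2,s]$. So this piece has no self-intersection either. Finally, the whole network stays within $C\lambda_0$ of the parameterized reference arcs. The parts $s\ge s_1/2$ of the legs have bounded curvature and meet $\partial\Omega$ orthogonally. For small $\lambda_0$ they therefore have no further intersections. \qed

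\section{Nonlinear stability of rotating solutions}\label{sec:stab}

\begin{theo}\label{th:main}
Let the surface energies be admissible. There are $\e,\eta>0$ with the following property. For every $m$ with $|m-1|<\e$ there are a number $\omega=\omega(m)$ and an embedded network $\Sigma_m$, with three sides and three unbounded legs, which satisfy (\ref{young}) and (\ref{soliton}). They depend continuously on $m$, and $\Sigma_1=\Sigma_*$.

Let $\Omega$ and the reference arcs be arbitrary and let $\lambda_0$ be small. Then $\cU(\lambda_0,\eta)$ is not empty. For every $\Gamma_0\in\cU(\lambda_0,\eta)$, the solution of (\ref{flow})--(\ref{outer}) is smooth and embedded on a finite interval $(0,t_*)$, and the grain shrinks to a point $x_0\in\Omega$ as $t\to t_*$. Moreover:
\begin{itemize}
\item[(i)] We have $|\kappa|\le C(t_*-t)^{-1/2}$, and
\[
(t_*-t)^{-1/2}R_{-\Theta(t)}(\Gamma_t-x_0)\to\Sigma_m\qquad\mbox{in }C^\infty_{\rm loc}.
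\]
\item[(ii)] The angle $\Theta$ satisfies $(t_*-t)\dot\Theta(t)\to\omega$.
\item[(iii)] The legs converge to three curves starting at $x_0$. On each of them, both the tangent angle and the polar angle about $x_0$ equal $(2\omega+o(1))\log(1/s)$ as $s\to0$.
\end{itemize}
\end{theo}
{\it Proof.}
Take $\eta$ and $\e$ from Proposition~\ref{pr:trap}, and decrease $\e$ so that $\e\le\delta_0$ and $\cU(\lambda_0,\eta)\ne\emptyset$. Existence, embeddedness and the curvature bound follow from Section~\ref{sec:est}.

Let $\tau_n\to\infty$. By Lemmas~\ref{lem:reg} and~\ref{lem:legs}, a subsequence of $y(\tau_n+\cdot)$ converges locally smoothly to an element of $\cA(\delta,m)$. By Theorem~\ref{th:unique} this element is unique. Its backward shifts in time also belong to $\cA(\delta,m)$, so it is a network $y_m$ independent of time. Hence $y(\tau)\to y_m$ as $\tau\to\infty$, and the limit does not depend on $\Omega$ or on $\Gamma_0$. Uniqueness and compactness also show that $y_m$ is continuous in $m$, and $y_1=\Sigma_*$. By Lemma~\ref{lem:emb}, $y_m$ is embedded, its legs are unbounded, and the remote parts of the legs of $y(\tau)$ do not return to bounded sets.

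The quantities $\alpha,\varpi,e$ converge to their values $\alpha_m,\varpi_m,e_m$ for $y_m$. Let $z$ be the zero of the field $\alpha_my-\varpi_mRy+e_m$. By (\ref{nflow}),
\[
\Sigma_m=\sqrt{2\alpha_m}\,(y_m-z)\qquad\mbox{solves (\ref{soliton}) with}\qquad\omega=\frac{\varpi_m}{2\alpha_m}.
\]
From $\lambda\dot\lambda\to-\alpha_m$ we get $\lambda^2=(2\alpha_m+o(1))(t_*-t)$. Since $\dot\Theta=\varpi/\lambda^2$, this proves (ii).

The point $x(t)=p_1+\lambda R_\Theta(z-p_1^*)$ has speed $|\alpha z-\varpi Rz+e|/\lambda=o(1/\lambda)$. By (\ref{timeint}) it converges to a point $x_0$, and $|x(t)-x_0|=o(\lambda)$. This proves (i).

By (\ref{legbound}) and (\ref{timeint}) the legs converge uniformly, and locally in $C^1$ for $s>0$. For small $s$ define $t_s$ by $\lambda(t_s)=s$. For $t\ge t_s$ we have $|\kappa(s,t)|\le C/s$. Interior estimates on cylinders of size comparable to $\lambda(t)$ give $|\kappa_s(s,t)|\le C/(s\lambda)$. Thus $|\theta_t|\le C/(s\lambda)$ by (\ref{evol}), and (\ref{timeint}) yields
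\[
\theta(s,t_*)=\theta(s,t_s)+O(1)=\Theta(t_s)+O(1).
\]
As $t_*-t_s$ is comparable to $s^2$, the statement about the tangent angle follows from (ii).

Finally, take $x_0$ as the origin. On a limit curve $G(0)=0$, and $G_s=1-\kappa H\ge1-c\delta-\Lambda s>0$ for small $s$. So the polar angle differs from the tangent angle by less than $\pi/2$. \qed

\medskip
It remains to decide whether the grain really rotates.

\begin{theo}\label{th:omega}
Let $r_j^*=|p_j^*|$. There is a constant $J_*>0$ such that
\begin{equation}\label{rate}
\omega(m)=\frac1{4J_*}\sum_{j=1}^3\bigl\{(r^*_{j+1})^2-(r^*_j)^2\bigr\}(m^j-1)+o(|m-1|).
\end{equation}
If the surface energies are also generic, then the three coefficients in this sum are nonzero, and $\omega(m)\ne0$ on an open subset of full measure of $\{|m-1|<\e\}$.
\end{theo}
{\it Proof.}
We work on $\Sigma_m$, whose vertices have radii $r_j$, and we let $m$ be close to $1$. Then $H>0$ on the sides. On the legs $|\kappa|\,r\le C\delta$. Since $\delta$ may be taken small, $G_s\ge1/2$ there, and so $r\ge s/2$. Integrating (\ref{first}) over the leg at $p_j$, we obtain
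\[
H^{3+j}(p_j)=-\omega I_j,\qquad
I_j=\frac1{m^{3+j}}\int_0^\infty G^2e^{-(r^2-r_j^2)/4m^{3+j}}ds>0 .
\]
By (\ref{torque}), the function $\log(\gamma H)$ on the boundary of the grain therefore jumps at $p_j$ by $\log(1+\omega E_j)$, where
\[
E_j=\frac{\gamma^{3+j}I_j}{\gamma^{j-1}H^{j-1}(p_j)}>0 .
\]
By (\ref{first}), it increases along $\Gamma^j$ by
\[
\frac{r_{j+1}^2-r_j^2}{4m^j}+\omega\int_{\Gamma^j}\frac{G^2}{m^jH}\,ds .
\]
The total change around the grain is zero. This gives the exact identity
\[
\omega J=-\sum_{j=1}^3\frac{r_{j+1}^2-r_j^2}{4m^j},\qquad
J=\sum_{j=1}^3\Bigl\{\int_{\Gamma^j}\frac{G^2}{m^jH}\,ds+\frac{\log(1+\omega E_j)}\omega\Bigr\},
\]
where the last quotient means $E_j$ if $\omega=0$. As $m\to1$ we have $\omega\to0$, $r_j\to r_j^*$ and $J\to J_*>0$. Since $\sum_j(r_{j+1}^2-r_j^2)=0$, we may replace $1/m^j$ by $1/m^j-1$ in the identity. This proves (\ref{rate}).

On $\Sigma_*$ we have $g(r_j^*)\cos a_j=g(r^*_{j+1})\cos b_{j+1}$. So (\ref{generic}) implies $r_j^*\ne r_{j+1}^*$. If $\omega(m)=0$, then $\Sigma_m$ is a homothetic grain. By Theorem~\ref{th:none} this happens only on a null set, which is closed because $\omega$ is continuous. \qed

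\medskip
A {\it tangent flow} at $(x_0,t_*)$ is a limit of the flows $\rho_n^{-1}(\Gamma_{t_*+\rho_n^2t}-x_0)$, $t<0$, with $\rho_n\to0$.

\begin{cor}
Let the surface energies be admissible and generic. For an open set of mobilities which has full measure in a neighborhood of $m=1$, and for all initial data in Theorem~\ref{th:main}, the grain turns through an infinite angle. The tangent flows at $(x_0,t_*)$ are exactly the flows
\[
\sqrt{-t}\,R_{\vartheta-\omega\log(-t)}\Sigma_m,\qquad\vartheta\in\mR/2\pi{\mathbb Z}.
\]
There are uncountably many of them and none is homothetic. At time $t_*$ each leg winds infinitely often around $x_0$ and has infinite total curvature.
\end{cor}
{\it Proof.}
We have $\omega\ne0$ by Theorem~\ref{th:omega}. Parts (i) and (ii) of Theorem~\ref{th:main} show that every tangent flow has the stated form. The function $\Theta$ is continuous and tends to $+\infty$ or to $-\infty$, so every $\vartheta$ occurs. A rotation which maps $\Sigma_m$ to itself permutes its three vertices. Hence there are only finitely many such rotations, so that uncountably many of these flows are distinct and none is homothetic. The last assertion is part (iii) of Theorem~\ref{th:main}. \qed

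\begin{rem}
By Lemma~\ref{lem:star} the corollary applies to coefficients arbitrarily close to $\beta^i=\gamma^i=1$. The network at time $t_*$ has no tangent directions at $x_0$. It is therefore not of the type from which the flow is restarted in \cite{INS,LMPS}. We do not treat the continuation beyond $t_*$. For mobilities far from one another, Theorem~\ref{th:none} still excludes homothetic grains, but we do not determine what replaces them.
\end{rem}

\end{document}
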